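\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definitiontemp}[thm]{Definition}
\newenvironment{defn}{\begin{definitiontemp}\normalfont}{\end{definitiontemp}}
\newenvironment{pf}{\begin{trivlist}\item[\hskip\labelsep{\it Proof.}]}{\end{trivlist}}
\newcommand{\qed}{\hbox to 0pt{}\nobreak\hfill\rule{2mm}{2mm}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\jump}{\boldsymbol{0}'}

\begin{document}

\title{Computable Dimension for Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{computable dimension} of a structure is the number of its
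computable copies up to computable isomorphism. We prove that every
computable abelian group has computable dimension $1$ or $\omega$,
as Goncharov conjectured. The new case is that of mixed groups of finite rank.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A computable structure is \emph{computably categorical} if any two of its
computable copies are computably isomorphic. When this fails, one counts
the copies up to computable isomorphism, and the result is the
\emph{computable dimension} of the structure. Goncharov discovered in
\cite{G80b} that every finite dimension occurs. Examples are now known
among integral domains and $2$-step nilpotent groups \cite{HKSS02}, and
among fields \cite{MPSS18}. In other classes the only possible values are
$1$ and $\omega$. This is so for linear orders and Boolean algebras
\cite{GD80} and for ordered abelian groups \cite{GLS03}.

In the early 1980s Goncharov conjectured that abelian groups form a class
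of the second kind. Work of that period by Nurtazin, Dobritsa, and Goncharov
\cite{N74,D83,G80a,G82} covers the torsion-free groups, the $p$-groups, and
the groups of infinite rank. (See also \cite{S81} and \cite{HMM15}.)
The next case was settled in 2018, when Melnikov and Ng \cite{MN18}
proved the conjecture for torsion groups. To our knowledge theirs is the
strongest earlier result. It leaves the mixed groups of finite rank, and
in this paper we deal with those. The outcome is
Theorem \ref{thm:main}: no computable abelian group has finite computable
dimension greater than $1$.

Two things separate this case from the torsion case. First, the torsion
subgroup need not be a direct summand. Divisibility relations can tie each
of its cyclic summands to a fixed element of infinite order, so that
one cannot alter a summand while leaving a given finite set alone.
Second, an isomorphism is free to move a basis. One cannot simply name
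the basis, because adding constants can change computable dimension
\cite{CGKS99}.

Our method comes from the work of Miller and Shlapentokh on algebraic
fields \cite[\S 7]{MS15}. They build a copy of a computably categorical
field out of finitely generated pieces, re-embedding the pieces as they go
and making no demand that the embeddings converge. Some computable
isomorphism must survive all their attempts to defeat it, and from its
survival they extract an algorithm for the orbit relation. We turn this
idea into a principle for abelian groups, Theorem \ref{thm:game}:
if the dimension is finite, then every suitable strategy for re-embedding can be
carried out to the end in the presence of a computable isomorphism.
Five strategies then yield enough algorithms to show that the
dimension is $1$. A related point of view appears in \cite{MN18}, where
computable categoricity of torsion groups is described by the failure of
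a diagonalization. We also rely on Goncharov's theorem about $\Delta^0_2$
isomorphisms, and on the method of extending height-preserving maps
which goes back to Ulm and to Kaplansky and Mackey \cite{KM51}.

Sections \ref{sec:computability} and \ref{sec:groups} collect background.
Section \ref{sec:reduction} reduces the problem to copies which differ at
a single prime $p$, and Section \ref{sec:game} proves the principle just
described. In Section \ref{sec:height} we show that the $p$-torsion elements
of infinite height must form a finite or a divisible group.
Section \ref{sec:divisible} prepares for the divisible case, and
Section \ref{sec:main} contains the main theorem.

\section{Background in Computability}
\label{sec:computability}

All groups are countable and abelian. The \emph{rank} of a mixed group $B$
is the dimension of $B\otimes\Q$, while the rank of a $p$-group is the
dimension of its socle. We abbreviate ``finitely generated'' to f.g., write
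$\varphi_e$ for the $e$-th partial computable function, and write $\cong_c$
for computable isomorphism.

\begin{thm}[Goncharov \cite{G82}]
\label{thm:gon}
If two computable structures are isomorphic by a $\Delta^0_2$ map but not
by a computable map, then they have computable dimension $\omega$.
\qed\end{thm}

The next result is also known (see \cite{G80a,G82,D83}). We recall a
proof, since it is often quoted only for torsion-free groups.

\begin{thm}
\label{thm:infrank}
A computable group $B$ of infinite rank has computable dimension $\omega$.
\end{thm}
\begin{pf}
Build a copy $C$ by means of finite injections $j$ from $\omega$ into $B$,
each preserving the finite diagram pulled back so far. We act against
$\varphi_e:B\to C$ while keeping $j$ fixed on a tuple $\vec c$ of higher
priority, with $j(\vec c)$ containing an element $a$ of infinite order.
Wait for $\vec b$ with $\varphi_e(\vec b)=\vec c$. Take the least $y$ not yet
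seen to be linearly dependent on $\vec b$, and wait for $c=\varphi_e(y)$
to enter the domain of $j$. Search for a version of $j$ in which $j(c)$
depends on $j(\vec c)$, and restrain $c$. If $y$ later turns out to depend
on $\vec b$, repeat. As the rank is infinite, this happens finitely often,
and $\varphi_e$ is not an isomorphism.

To see that the search ends, suppose $j(c)$ is independent of $j(\vec c)$.
Write the group generated by the range of $j$ as $H\oplus\la x\ra$, with
$j(\vec c)\subseteq H$ and with $j(c)-dx$ dependent on $j(\vec c)$ for some
integer $d$. Fix $H$ and send $x$ to $ma$. For large $m$ this is injective
on the range of $j$. So the usual finite-injury arrangement makes $j$
converge to a $\Delta^0_2$ isomorphism, and Theorem \ref{thm:gon} applies.
\qed\end{pf}

In a computable group of finite rank we can fix a maximal independent set
and compute the rational coordinates of any element. Hence the torsion
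subgroup and its primary components are computable. Moreover we can compute a
presentation of any f.g.\ subgroup and decide membership in it.
We use these facts freely. A homomorphism on a f.g.\ group is a finite
object, so one with a prescribed c.e.\ property can be found by a search
whenever it exists.

\section{Useful Results on Abelian Groups}
\label{sec:groups}

Our reference for group theory is \cite{F70}. Fix a prime $p$ and a computable
group $B$ of finite rank $r$. Heights are $p$-heights, and
$S[p]=\{x\in S:px=0\}$. We write $T=T(B)$ for the $p$-primary component of the
torsion subgroup, and
$$G=G(B)=\bigcap_n p^nT.$$
Notice that $T\cap p^nB=p^nT$. Call a $p$-group $S$ \emph{wide} if every
$(p^nS)[p]$ is infinite.

Throughout, $Q$ is a f.g.\ subgroup of $B$ of rank $r$ whose torsion is
a $p$-group. We let $P=(B/Q)_p$ be the $p$-component of $B/Q$, and let
$\bar x\in P$ be the $p$-component of $x+Q$. We define $I\leq B$ by
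$$Q\leq I,\qquad I/Q=\bigcap_n p^nP.$$
Finally, $B_s$ is generated by $Q$ and the first $s$ elements of $B$.
For a second group $B'$ we use the same letters with primes.

\begin{defn}
\label{defn:neighbor}
Computable groups $B$ and $B'$ are \emph{$p$-neighbors} if some isomorphism
$\theta_0:B\to B'$, not necessarily computable, induces a computable
isomorphism $B/T\to B'/T'$. We then identify both quotients with one group
$N$, and identify $Q$ with $\theta_0(Q)$. A homomorphism between subgroups
of $B$ or $B'$ containing $Q$ is \emph{admissible} if it fixes $Q$ pointwise
and commutes with the projections to $N$.
\end{defn}

The case $B'=B$, $\theta_0=\id$ is included. Two admissible maps
$Y\to B'$ differ by a homomorphism $(Y/Q)_p\to T'$, and adding such a
homomorphism preserves admissibility.

\begin{lemma}
\label{lemma:extend}
Let $S$ and $S_1$ be $p$-groups.
\begin{enumerate}
\item[(a)] If $H/K$ is finite and $d:K\to S$ maps $K\cap p^iH$ into $p^iS$
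for all $i$, then $d$ extends to $H$.
\item[(b)] Let $U$ be finite with $p^mU=0$. Suppose that $\alpha:U\to S_1$ and
$d:U\to S$ are such that $\alpha(x)\in p^iS_1$ implies $d(x)\in p^iS$, for all
$i\leq n+m$. Then some $g:S_1\to S$ with finite image has
$g\alpha\equiv d\pmod{p^nS}$. If $\alpha^{-1}(p^nS_1)=0$, we can have $g\alpha=d$.
\end{enumerate}
\end{lemma}
\begin{pf}
For (a), decompose $H/K$ into cyclic groups of prime-power order. If $x+K$
generates a summand of order $k$, let $d(x)$ be a solution of $ky=d(kx)$.

For (b), take a finite group $E$ with $p^{n+m}E=0$ and an embedding
$\iota:U\to p^nE$. (For the last assertion, take $E=0$ and $\iota=0$.) Then
$(\alpha,\iota)$ embeds $U$ in $S_1\oplus E$, and the nonzero elements of the
image have height less than $n+m$. So the image lies in a bounded direct
summand \cite[\S 27]{F70}, and hence in a finite one. Extend $d$ to that
summand by (a), extend it by $0$ on a complement, and restrict to $S_1$.
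\qed\end{pf}

\begin{lemma}
\label{lemma:move}
Let $T$ be wide, and let $Q\leq K\leq H\leq B$ with $H$ f.g.
\begin{enumerate}
\item[(a)] For each $n$ and each finite $\Phi\leq T$, some embedding
$h:(H/K)_p\to p^nT$ has image meeting $\Phi$ trivially. An admissible map
$H\to B$ which is injective on $K$ becomes injective when a suitable such $h$
is added to it.
\item[(b)] Let $c\in H[p]$, $c\notin p^{l+1}H+K$, $z\in(p^lT)[p]$, and $n\geq l$.
There is an admissible embedding $e:H\to B$ fixing $K$, with
$e(c)\equiv c+z\pmod{p^nT}$ and with $e\equiv\id\pmod{p^lT}$ on $H[p]$.
If $c+z\notin K$, we can have $e(c)=c+z$.
\end{enumerate}
\end{lemma}
\begin{pf}
To obtain $h$, take roots of sufficiently high elements of $T[p]$ which are
independent over $\Phi$. Given an admissible $u$, let $\Phi$ contain $T\cap u(H)$.
If $u(x)+h(x)=0$, then $u(x)=h(x)=0$. So $x\in T$, then $x\in K$, and then $x=0$.

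For (b), take $\pi:H/K\to\Z/p^{l+1}$ with $\pi(c)=p^l$, and $z'\in T$ with
$p^lz'=z$. Apply (a) to $x\mapsto x+\pi(x)z'$, over $K$ or over $K+\la c\ra$.
\qed\end{pf}

\begin{lemma}
\label{lemma:homog}
Let $B,B'$ be $p$-neighbors, and let $Y\geq Q$ be f.g.\ with $p^m(Y/Q)_p=0$.
Suppose that $u:Y\to B'$ is admissible and that
$$x\in p^iB\iff u(x)\in p^iB'\qquad(x\in Y,\ i\leq n+m).$$
Then some admissible isomorphism $B\to B'$ is congruent to $u$ on $Y$
modulo $p^nT'$. If $(Y/Q)_p\cap p^nP=0$, it can be chosen to extend $u$.
\end{lemma}
\begin{pf}
We may assume $B'=B$. Apply Lemma \ref{lemma:extend}(b) to $U=(Y/Q)_p$ twice:
with the inclusion into $P$ and $d=u-\id$, and with
$\bar x\mapsto\overline{u(x)}$ and $d=\id-u$. We obtain $h,h':B/Q\to T$ with
finite images such that $1+h\equiv u$ and $(1+h')u\equiv\id$ on $Y$,
modulo $p^nT$. So $\sigma=1-(1+h')(1+h)$ maps $Y$ into $p^nT$.

The endomorphisms $h,h'$ generate a finite non-unital ring $J$, which is
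an ideal in a finite unital ring $\Z/p^k\oplus J$. By Bass's theorem
\cite[20.9]{L01}, an equation $b'b+\sigma=1$ in a finite ring implies that
$b+a\sigma$ is a unit for some $a$. Thus some $1+h+a\sigma$ has an inverse
in $1+J$. It is an admissible automorphism of $B$, and $a\sigma(Y)\subseteq p^nT$.
Under the additional hypothesis, both applications of
Lemma \ref{lemma:extend}(b) give equalities, and $\sigma(Y)=0$.
\qed\end{pf}

Since $Y/p^iY$ is finite, $\jump$ can decide the hypotheses of this lemma.

\begin{lemma}
\label{lemma:I}
The group $(T\cap I)/G$ is finite, and $I/(G+Q)$ has finite rank. If $K\geq Q$
is f.g., $x+Q\in P$, and $x\in p^nB+K$ for every $n$, then $x\in I+K$.
\end{lemma}
\begin{pf}
For finite $U\leq T\cap I$ and large $n$, the group
$U/(U\cap G)=U/(U\cap p^nB)$ embeds in $(Q+p^nB)/p^nB$. So $(T\cap I)/G$
has finite rank. It is reduced, since $T/G$ is, and therefore finite.
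Also $I/((T\cap I)+Q)$ embeds in $\Z(p^\infty)^r$. The last assertion holds
because one coset in the finite group $K/Q$ serves for infinitely many $n$.
\qed\end{pf}

In particular, adjoining finitely many elements of $I$ to $Q$ does not change $I$.

\begin{prop}
\label{prop:easy}
If $T$ is not wide, or if $I/Q$ is finite, then $B$ is $\Delta^0_2$-isomorphic to each
of its $p$-neighbors $B'$.
\end{prop}
\begin{pf}
Consider the admissible maps $u:Y\to B'$, with $Y$ f.g., which extend to admissible
isomorphisms. It suffices to show that they form a $\Sigma^0_2$ set, for then $\jump$
can go back and forth. If $I/Q$ is finite, replace $Q$ by $I$. Then every
$(Y/Q)_p$ meets some $p^nP$ trivially, and Lemma \ref{lemma:homog} gives the claim.

If $T$ is not wide, some $D=p^nT$ is divisible of finite rank. We claim that
$u$ extends iff it is injective and satisfies the displayed condition of
Lemma \ref{lemma:homog} for this $n$. By that lemma we may assume that $B'=B$
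and that $u-\id$ maps into $D$. Extend the restriction of $u$ to $Y\cap D$ to an
automorphism $\alpha$ of $D$. The maps $u-\id$ and $\alpha-\id$ have a common
extension $h:B\to D$, and $\id+h$ is the required automorphism.
\qed\end{pf}

\section{A First Reduction}
\label{sec:reduction}

Our first construction shows, in a simple setting, how a requirement which
cannot be satisfied yields an algorithm.

\begin{prop}
\label{prop:reduce}
Let $A$ be a computable group of finite rank and finite computable dimension.
Suppose that, for every $p$, any two computable copies of $A$ which are
$p$-neighbors are computably isomorphic. Then $A$ is computably categorical.
\end{prop}
\begin{pf}
Suppose that $B^0\not\cong_cB^1$ are computable copies. Let $A_1,\ldots,A_k$ represent all
the computable copies, and choose $\epsilon(m)$ with $A_m\not\cong_cB^{\epsilon(m)}$.
Using a classical isomorphism, regard one free group $F$ of full rank as a
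subgroup of both $B^0$ and $B^1$. For each prime $q$ let
$B^\epsilon_q=\{x:\exists n\ q^nx\in F\}$. Then $B^\epsilon$ is the sum of these
components, amalgamated over $F$, and $B^0_q\cong B^1_q$ over $F$.

We build an amalgam $C$ of components $C_q$. At each stage the f.g.\ part
of $C_q$ built so far is embedded over $F$ in one of $B^0_q,B^1_q$, and we extend
it by copying more of that group. We can switch to the other group at
any time, by searching for an embedding into it over $F$.

The statement that $\varphi_e$ is an isomorphism from $A_m$ onto $C$ is $\Pi^0_2$.
So, using the Recursion Theorem, we may let each pair $\la e,m\ra$ issue
signals, infinitely many iff the statement holds. At each stage, $C_q$ copies
$B^{\epsilon(m)}_q$ for the least $\la e,m\ra$ which has issued more than $q$ signals,
and copies $B^0_q$ if there is none. Each component switches finitely often, so
$C\cong A$. Hence there is a least $\la e,m\ra$ which signals infinitely often.

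For almost every $q$, the component $C_q$ copies $B^{\epsilon(m)}_q$ forever after the
$(q+1)$-st signal of this pair. So for almost every $q$ we can uniformly compute an
isomorphism between these components over $F$. Replace the remaining components of $C$, one
at a time, by those of $B^{\epsilon(m)}$. A replacement at $p$ produces a
$p$-neighbor, since modulo torsion an isomorphism of $p$-components is
determined by its restriction to $F$. Thus
$A_m\cong_cC\cong_cB^{\epsilon(m)}$, a contradiction.
\qed\end{pf}

\section{Games for Building Copies}
\label{sec:game}

Return to the fixed $B$, $p$, and $Q$. A \emph{move} from a f.g.\ group $H$,
with $Q\leq H\leq B$, is an admissible embedding of $H$ into another such group.
A computable sequence of moves has a computable direct limit $C$, which
contains $Q$ and projects to $N$ with kernel $T(C)$. At any moment the part of
$C$ built so far is identified with the current group $H$. We always call this
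identification $j$. It changes with each move, and it need not converge.

Let $V=Q\otimes\Q$, which we identify with $B\otimes\Q$ and with $C\otimes\Q$.
Let $\Lambda\subseteq\mathrm{End}(V)$ be the $\Q$-span of the maps induced by
automorphisms of $B$. Being a subspace of a finite-dimensional rational
vector space, $\Lambda$ is computable.

\begin{defn}
\label{defn:game}
The \emph{game on $k$ boards} builds $k$ sequences of moves, starting from
arbitrary groups $K_1,\ldots,K_k$, with limits $C_1,\ldots,C_k$. In each round our
opponent does one of two things.
\begin{itemize}
\item He \emph{proposes} a move on each board. It must fix pointwise the group
produced there by our own last move (initially, $K_a$). We either accept
the proposal, or reject it and make moves of our own.
\item He \emph{signals}. This means that he names a group $\Delta=B_n$, with $n$ larger than
before, and embeddings $\psi_a$ of $\Delta$ into the parts of the $C_a$ built so far.
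Each $\psi_a$ must extend its earlier versions and induce a map
$\gamma_a\in\Lambda$ on $V$. Its range must contain $K_a$ and everything built on
board $a$ before the preceding signal. We must reply with moves of our own,
which are identity maps unless we say otherwise.
\end{itemize}
Our moves on board $a$ must fix $K_a$ pointwise. A \emph{strategy} is a computable
rule which supplies a legal response in every legal position. It is
\emph{finitary} if it rejects only finitely many proposals in every play with finitely many
signals. A play is \emph{complete} if it has infinitely many signals.
\end{defn}

In a complete play each $\psi_a$ becomes an isomorphism from $B$ onto $C_a$.
Also, the opponent moves each element only finitely often. If the same is
true of us, then $j$ converges to an embedding of the limit into $B$.

\begin{thm}
\label{thm:game}
If $B$ has finite computable dimension, then every finitary strategy is followed
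in some complete computable play.
\end{thm}
\begin{pf}
We build $k$ sequences of moves, starting from $Q$. For each
$e=\la e_1,\ldots,e_k\ra$ there is a requirement $\mR_e$, which while active
runs its own instance of the strategy. The active requirements
form an initial segment. An active $\mR_e$ can be signaled at stage $s$ if the values of
$\varphi_{e_1,s},\ldots,\varphi_{e_k,s}$ on the generators of some $B_n$, $n\leq s$,
constitute a legal signal in its game.

At stage $s$, signal the least such $\mR_e$, deactivate the later requirements,
and take its reply as the candidate move. If there is no such $\mR_e$, the candidate
consists of the inclusions $H_a\leq H_a+B_s$. Propose the candidate to each of the other active
requirements in turn, from the last to the first. A requirement which rejects
substitutes its own move as the candidate and deactivates all later
requirements. Execute the final candidate. Then activate the least inactive $\mR_e$,
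with the current groups as its starting position, provided that they all contain $B_e$.

The proposals are legal, because a later requirement was activated after the last
move of an earlier one and fixes its own starting position. So a requirement
which is never again deactivated follows the strategy in a computable
play, all of whose moves are executed.

Suppose that no such play is complete. By induction, each $\mR_e$ is activated
for a last time and makes only finitely many moves. Its last starting position is fixed
by all subsequent moves and contains $B_e$. Hence on each board $j$ converges to an
admissible $\Delta^0_2$ isomorphism $C_a\to B$. By Theorem \ref{thm:gon} there
are computable isomorphisms $\varphi_{e_a}:B\to C_a$. Their compositions with
the limits of $j$ are automorphisms of $B$, so they induce elements of $\Lambda$.
Then $\mR_e$ is signaled infinitely often after all.
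\qed\end{pf}

The purpose of having several boards is to cancel the effect of the $\psi_a$ on a
basis. Suppose $k>r^2$. After the first signal, choose $r^2$ \emph{passive} boards
whose maps $\gamma_b$ generate the same $\Z_{(p)}$-module as all of
$\gamma_1,\ldots,\gamma_k$. This is possible by Nakayama's Lemma. Each of the other,
\emph{active}, boards $a$ has an integer relation
$n_a\gamma_a+\sum_bn_{ab}\gamma_b=0$ with $p\nmid n_a$, where $b$ ranges over the
passive boards. So $n_aj\psi_a+\sum_bn_{ab}j\psi_b$ takes torsion values.
Taking $p$-components and dividing by $n_a$ gives a homomorphism
$$\beta_a:\Delta\to T.$$
We make only identity moves on passive boards. A move $\id+h$ of ours on an active
board $a$ adds $hj\psi_a$ to $\beta_a$, and nothing else changes a value of
$\beta_a$. All the $\beta_a$ vanish, at all times, on a free subgroup $F$ of finite
index in $Q$, which we can find at the first signal.

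\section{Elements of Infinite Height}
\label{sec:height}

In this section we assume that $B$ has finite computable dimension and that $T$ is wide.

\begin{lemma}
\label{lemma:ce}
If $G$ is finite, then so is $I/Q$, and if $G$ is bounded, then so is $I/Q$.
If $p^kG$ is infinite, then $(p^kG)[p]$ has an infinite c.e.\ subgroup.
\end{lemma}
\begin{pf}
Use one active board. At each signal after the first, let $\Delta^-$ be the preceding value
of $\Delta$. Reply with $\id+h$, where $h$ embeds $(H/j\psi(\Delta^-))_p$ in $T$
and its image meets $\beta(\Delta)+(T\cap\Delta)+(T\cap H)$ trivially. Accept all proposals.

A complete computable play yields a computable homomorphism $\beta:B\to T$.
Let $\Delta_0$ be the first value of $\Delta$. If $x\notin\Delta_0$ and $x+Q\in P$,
then $\beta(x)$ enters $\Delta$ strictly later than $x$ does. In particular
$I\cap\ker\beta\subseteq\Delta_0$. Since $\beta(Q)$ is finite, we also have
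$\beta(I)\subseteq G+\beta(Q)$. This proves the first sentence.

For $x\in p^kG\setminus\Delta_0$, the elements $\beta^n(x)$ are distinct, lie in $p^kG$,
and have order at most that of $x$. So the group they generate has infinite socle.
\qed\end{pf}

We would like to move an element of $G$ to a place where it cannot belong.
To use Lemma \ref{lemma:move}(b), we must see that it is high in $B$ while it is
still low in the current group $H$. The next lemma provides such moments.

\begin{lemma}
\label{lemma:prompt}
If $G$ is not divisible, then there is an increasing computable function $f$
with the following property. Every $(r+1)$-dimensional subspace of $G[p]$ meets
$p^iB_{f(i)}$ nontrivially for infinitely many $i$.
\end{lemma}
\begin{pf}
Fix $x\in G\setminus pG$ and a computable sequence $y_n\in p^nT$ with $py_n=x$.
Each $y_n$ has finite height, and $y_n-y_i\in T[p]$.

Use $p^{r+1}-1$ active boards. List the $(r+1)$-dimensional subspaces of $T[p]$,
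each infinitely often. We call the entries \emph{tasks}, and give earlier entries
higher priority. A task $U$ assigns a different active board to each nonzero
$u\in U$. Referring to that board, write $\beta(u)$ for $\beta_a(u)$, and
$\lambda(u)\leq\infty$ for the height of $j\psi(u)$ in $H/K$. Notice that $\lambda(u)$
never decreases.

A running task has a number $n$, a clock $i$, and a set $Z\subseteq U\setminus\{0\}$.
It maintains the congruences
\begin{equation}
\label{eq:guard}
\beta(u)\equiv y_n\pmod{p^{\min(\lambda(u)+1,\,i)}T}\qquad(u\in Z).
\end{equation}
Its \emph{precision} is the largest exponent appearing here, or $0$ if $Z=\emptyset$.

\emph{Action at a signal.} In round $s$ we visit the first $s$ tasks in order.
Consider a task which is not running and has not succeeded. It starts, with $n=i=s+1$ and
$Z=\emptyset$, if $U\subseteq\Delta\cap B_s$ and each $\lambda(u)$ is at least the
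precision of every earlier task. A task which is already running \emph{ticks} if
\begin{equation}
\label{eq:tick}
u\in p^{\min(\lambda(u),\,i)}\Delta+F\qquad\text{for all nonzero }u\in U.
\end{equation}
This implies $\beta(u)\in p^{\min(\lambda(u),\,i)}T$. If at a tick $Z$ is empty, or some
$u\in Z$ has $\lambda(u)\geq i$, then the task \emph{resets}. In either case
$y_n\in p^iT$: in the first because $n=i$, and in the second by (\ref{eq:guard}).
To reset, put $Z=\{u\neq0:\lambda(u)<i\}$. If this set is empty, the task
\emph{succeeds} and stops forever. Otherwise, on the board of each $u\in Z$, make the
move $H\to e(H)$ given by Lemma \ref{lemma:move}(b) with $c=j\psi(u)$,
$l=\lambda(u)$, and $z=-\beta(u)$, so that afterwards $\beta(u)\in p^iT$.
This establishes (\ref{eq:guard}) and changes no value of $\lambda$.
Every tick ends by increasing $i$ by $1$. A reset cancels all later running tasks
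and ends the round.

\emph{Action at a proposal.} The proposed move is shown to the running tasks, from
the last to the first. Suppose that it would increase $l=\lambda(u)$ for some $u\in Z$ with
$l<i$. It changes $c=j\psi(u)$ only by an element of $p^{l+1}T$ (see below), so
$c\in p^{l+1}B+K$. The task then \emph{intervenes}. It applies Lemma \ref{lemma:move}(b) to $c$ with
$$z=y_n-y_i-\beta(u)\in(p^{l+1}T)[p],$$
obtaining $e$ which makes $\beta(u)\equiv y_n\pmod{p^iT}$. It finds $w\in B$ with
$e(c)\in p^{l+1}w+K$. It replaces the proposed moves by the single move $H\to e(H)+\la w\ra$,
which is shown in turn to the earlier tasks, and it cancels all later running tasks.

Because of the starting condition, a move made by a task changes the elements of $H[p]$
only by elements of $p^{m}T$, where $m$ is at least the precision of every earlier task.
Precisions grow only at resets and interventions. The opponent does not move $j\psi(u)$ at all.
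This justifies the parenthesis above and shows that (\ref{eq:guard}) is maintained.
Each executed intervention raises some $\lambda(u)$ which is below its clock, so the
strategy is finitary. Fix a complete computable play.

We claim that each task resets or intervenes only finitely often. By induction it is
cancelled finitely often, so $n$ is eventually fixed. Resets require
$y_n\in p^iT$, so they cease. At every later tick, (\ref{eq:guard}) and (\ref{eq:tick})
give
\begin{equation}
\label{eq:bound}
y_n\in p^{\lambda(u)}T\qquad(u\in Z).
\end{equation}
So either the clock is bounded or these $\lambda(u)$ are bounded, and the claim follows.

Let $Y=F+\sum_a\psi_a^{-1}(K_a)$ and $Y_\infty=\bigcap_l\big(Y\cap(p^lB+F)\big)$. As $Y/F$ is
finite, $Y_\infty=Y\cap(p^{l_0}B+F)$ for some $l_0$. For fixed $i$, the following hold at every
sufficiently late signal, because the $\psi_a$ become isomorphisms:
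\begin{itemize}
\item $B_i\subseteq\Delta$ and $Y_\infty\subseteq p^i\Delta+F$;
\item $u\in p^{\min(\lambda(u),\,i)}\Delta+Y$ for all $u\in B_i[p]$, with $\lambda$
computed on any active board.
\end{itemize}
Let $t(i)$ be the first round after $t(i-1)$ with a signal at which they hold.
Since $Y_\infty$ is f.g., $t$ is computable. Choose an increasing computable $f$ such that
$\Delta\subseteq B_{f(i)}$ in round $t(i)$.

Now let $U\leq G[p]$ have dimension $r+1$. Then each $\lambda(u)$ tends to $\infty$, so
every task for $U$ is eventually started and never again cancelled. Consider one so
far down the list that it starts with its clock and all its $\lambda(u)$ at least $l_0$.
Suppose that its clock is $i$ in round $t(i)$. For nonzero $u\in U$, write $u=p^lb+y$, where
$l=\min(\lambda(u),i)$, $b\in\Delta$, and $y\in Y$. Since $u\in G$, we have
$y\in Y\cap p^lB\subseteq Y_\infty$. So (\ref{eq:tick}) holds. By induction, until
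the task succeeds, its tick with clock value $i$ occurs by round $t(i)$.

If it never succeeded, it would tick infinitely often with a fixed $Z\neq\emptyset$,
and (\ref{eq:bound}) would put $y_n$ in $G$. So it succeeds at some clock value $i$,
and then (\ref{eq:tick}) gives $U\subseteq p^iB_{f(i)}+F$. Since $F$ has $r$ generators,
$U$ meets $p^iB_{f(i)}$ nontrivially. Later tasks for $U$ give arbitrarily large values of $i$.
\qed\end{pf}

\begin{prop}
\label{prop:div}
$G$ is either finite or divisible of infinite rank.
\end{prop}
\begin{pf}
By Lemma \ref{lemma:ce}, an infinite $G$ has infinite rank. Suppose it is infinite
and not divisible. If $G$ is unbounded, choose $k$ and $z\in G[p]\setminus p^kG$.
If $G$ is bounded, let $k=0$, and use Lemmas \ref{lemma:ce} and \ref{lemma:I} to
enlarge $Q$ so that $I=G+Q$. In both cases let $W\leq(p^kG)[p]$ be infinite and c.e.,
and let $f$ be as in Lemma \ref{lemma:prompt}.

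We play on one board. Wait for an $(r+1)$-dimensional $U\leq W\cap\Delta$ with
$j\psi(U)\cap K=0$. Then \emph{watch} the proposals, as follows. Given a proposal
$H\to H'$, let $p^m$ and $p^{m'}$ be the exponents of $(H/K)_p$ and $(H'/K)_p$.
If some nonzero $c\in j\psi(U)$ lies in $p^mB_{f(m')}$, we \emph{catch} $c$ and act as
described below. Otherwise we accept. A caught element lies in $p^mT$ but not in $p^mH+K$.

In a complete play we cannot watch forever. If we did, $j\psi(U)$ would be a fixed
subspace of $G[p]$, and $m$ would tend to infinity. So every large $i$ would satisfy
$m\leq i<m'$ in some round, and Lemma \ref{lemma:prompt} would produce a catch.

Suppose $G$ is unbounded. On catching $c$, choose $w\in W$ with $z+w\notin K$, and move
$c$ to $z+w$ by Lemma \ref{lemma:move}(b). Accept everything afterwards. This strategy is
finitary. In a complete play $j\psi$ converges to an endomorphism of $B$ which
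maps an element of $p^kG$ to $z+w\notin p^kG$. That is impossible.

Suppose $G$ has exponent $p^g$. Take $x\in G$ of order $p^g$, and a computable sequence
$y_n\in p^nT$ with $py_n=x$. On catching $c$ in round $s$, put $n=i=m+s$ and move $c$ into
$p^nT$. We continue to write $c$ for its current image, and maintain
$$c\equiv y_n\pmod{p^iT},\qquad c\notin p^iH+K.$$
If a proposal would violate the second condition, we reject it, use
Lemma \ref{lemma:move}(b) to move $c$ to $y_n-y_{i+1}$ modulo $p^{i+1}T$, and increase $i$.
If we ever see an element of $K\cap p^nT$ of order $p^{g+1}$, we abandon $c$ and resume watching.

The finitely many elements of $K$ of order $p^{g+1}$ have finite heights, so we abandon only
finitely often. Each rejection after the catch shows that $y_n\in p^iB+K$. If one catch led to infinitely many,
then $y_n\in G+K$ by Lemma \ref{lemma:I}. Then $K\cap p^nT$ would contain an element of
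order $p^{g+1}$, and we would have abandoned $c$. So the strategy is finitary.
In a complete play the last caught element is never abandoned, and it has finite
height in $C$. But it lies in $\psi(G)$, a contradiction.
\qed\end{pf}

Keeping an element at finite height by making it follow the roots of an element of
$G\setminus pG$, as we have just done, is an idea familiar from Khisamiev's work on
limitwise monotonic functions \cite{K98}.

\section{Divisible Subgroups}
\label{sec:divisible}

In this section we assume that $B$ has finite computable dimension and that $G$ is divisible
of infinite rank. Then $B\oplus W\cong B$ for every divisible $p$-group $W$.
The lemmas apply equally to all computable copies of $B$.

\begin{lemma}
\label{lemma:absorb}
$B$ has a computable direct summand $D$, with a computable projection, which is a
divisible $p$-group of infinite rank. Hence $B\oplus W\cong_cB$ for every computable
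divisible $p$-group $W$.
\end{lemma}
\begin{pf}
Two of the groups $B\oplus\Z(p^\infty)^a$ are computably isomorphic. So for some
$B^*=B\oplus\Z(p^\infty)^a$ and $b>0$ there is a computable isomorphism
$\kappa:B^*\oplus\Z(p^\infty)^b\to B^*$. The groups $\kappa^n(\Z(p^\infty)^b)$, $n\geq1$, are
independent. Projecting their sum to $B$ gives a c.e.\ divisible subgroup of infinite rank.

In its socle choose $d_0,d_1,\ldots$ with $d_k\notin B_k+\la d_0,\ldots,d_{k-1}\ra$,
extend each $d_k$ to a copy of $\Z(p^\infty)$, and let $D$ be the sum. Then $D[p]$ is
computable. So is $D$, by recursion on orders: if $px=px'$ with $x'\in D$, then $x\in D$ iff
$x-x'\in D[p]$. As $B/D$ is computable of finite rank, we can extend the identity on $D$ to a
projection, one generator at a time. Finally $D\oplus W\cong_cD$, since both groups
decompose effectively into copies of $\Z(p^\infty)$.
\qed\end{pf}

\begin{lemma}
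\label{lemma:split}
Let $Y\cong B$ be a computable subgroup of $B$ such that $B/Y$ is a $p$-group and
all the natural maps $Y/p^nY\to B/p^nB$ are bijective. Then $B=Y\oplus W$ for a c.e.\
divisible $p$-group $W$, and so $Y\cong_cB$.
\end{lemma}
\begin{pf}
Each $\xi\in(B/Y)[p]$ has infinitely many representatives in each $(p^mT)[p]$.
Indeed, write $\xi=p^mb+Y$ and $p^{m+1}b=p^{m+1}y$ with $y\in Y$. Then $p^m(b-y)$ is
one representative, and we obtain infinitely many because $T(Y)$ is wide.

Fix a computable basis $\xi_0,\xi_1,\ldots$ of $(B/Y)[p]$, and let $d_k$ be as in the last
proof. Play on one board, accepting all proposals. Let $H^-$ be the group produced
by our last \emph{action}, or $K$ if there has been none. At a signal, suppose that some $\xi_i$ is unused
and that some $d_k\in\Delta$ has $c=j\psi(d_k)\notin H^-$. We then act, by a move which fixes $H^-$
and sends $c$ into the first unused coset $\xi_i$. Lemma \ref{lemma:move}(b) provides such a
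move, taking $l$ with $p^l(H/H^-)_p=0$.

In a complete computable play every $\xi_i$ is used, and $j\psi$ converges to a computable
embedding of $B$ into itself. Let $W$ be the image of those copies of $\Z(p^\infty)$ on whose
$d_k$ we acted. The map $W\to B/Y$ is bijective on socles, and $W$ is divisible,
so it is an isomorphism. The last assertion follows from Lemma \ref{lemma:absorb}.
\qed\end{pf}

We do not yet know that $p$-neighbors are $\Delta^0_2$-isomorphic. However, $\jump$ can
compute an isomorphism on a complement to the elements of infinite height.

\begin{lemma}
\label{lemma:theta}
Let $B'$ be a $p$-neighbor of $B$. We can choose $Q$ so that $I/Q$ is divisible, and then
choose an admissible isomorphism $\theta:B\to B'$ and a decomposition $P=R\oplus I/Q$
with the following properties. The group $R$ is a direct sum of cyclic groups, whose generators $\jump$ can
enumerate, and $\jump$ can compute $\theta$ on $L=\{x\in B:\bar x\in R\}$.
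\end{lemma}
\begin{pf}
Begin with a free $Q$, and write $B=G\oplus B^\circ$ with $Q\leq B^\circ$. By
Lemma \ref{lemma:I} we can enlarge $Q$ within $I\cap B^\circ$ so that $I/Q$ is divisible and
$T\cap I\leq G+Q$. Then $Q\cap G=0$, and the images $\bar T,\bar G$ in $P$ satisfy
$\bar T\cap I/Q=\bar G$.

There is a $\Sigma^0_2$ subspace $S$ with $\bar T[p]=S\oplus\bar G[p]$. To find it, take a
computable basis $e_0,e_1,\ldots$ of $\bar T[p]$, and let $S$ be spanned by those $e_k$ for
which all elements of $e_k+\la e_0,\ldots,e_{k-1}\ra$ have finite height in $P$.
Choose $S'$ in the same way for $B'$. Since $P/\bar T$ has finite rank, there is a finite
$\Phi$ with
$$P[p]=\Phi\oplus S\oplus(I/Q)[p],\qquad P'[p]=\theta_0\Phi\oplus S'\oplus(I'/Q)[p].$$

Consider the restrictions $u:Y\to Y'$ of admissible isomorphisms for which $Y/Q$ is a finite
pure subgroup of $P$, its socle lies between $\Phi$ and $\Phi\oplus S$, and the socle of $Y'/Q$ lies between
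$\theta_0\Phi$ and $\theta_0\Phi\oplus S'$. By Lemma \ref{lemma:homog} they form a $\Sigma^0_2$ set.
A finite pure subgroup with socle in $\Phi\oplus S$ is a direct summand, and by adding one
cyclic summand we can adjoin any new $z\in\Phi\oplus S$ to its socle. In particular some finite pure
subgroup has socle $\Phi$, so our set contains a restriction of $\theta_0$.

Let $u$ be in the set, extended by the isomorphism $\theta_1$, and let $z\in S\setminus Y/Q$.
Adjoin $z$ as above to get $Y_1/Q$. Write $\theta_1(z)=z'+\bar g$, with $z'\in S'$ and
$g\in G'$. Then $pg\in Q\cap G'=0$. As $Y_1/Q$ meets $\bar G$ trivially, $z\notin Y/Q+\bar G$.
So some $h:B/Q\to G'$ vanishes on $Y/Q+\bar G$ and sends $z$ to $-g$.
Now $\theta_1+h$ is an admissible isomorphism, since it agrees with $\theta_1$ on $G$ and
modulo $G'$. Its restriction to $Y_1$ belongs to our set and extends $u$.
The same argument works in the other direction.

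Thus $\jump$ can go back and forth to build an isomorphism between the preimages of pure subgroups
$R\leq P$ and $R'\leq P'$ with socles $\Phi\oplus S$ and $\theta_0\Phi\oplus S'$. The subgroup
$R\oplus I/Q$ is pure and contains $P[p]$, so it equals $P$. Likewise $R'\oplus I'/Q=P'$.
Define $\theta$ by the map just built on the preimage of $R$, and by $\theta_0$ on $I$ and on
$\{x:\bar x=0\}$. On the last group there is only one admissible map, and it is computable.
\qed\end{pf}

Here is a device which we will use three times. Suppose that $\jump$ computes a
homomorphism $\eta$ on a $\jump$-computable chain of f.g.\ groups $Z_0\leq Z_1\leq\cdots$.
Suppose we are given $n$, a f.g.\ subgroup $E$ of the domain of $\eta$, and a c.e.\ property of the
restriction of $\eta$ to $E$. Search for a stage $s\geq n$ and a map on $E$ with that property
which agrees, for all $m\leq n$, with the stage-$s$ guess at $\eta$ on $E\cap Z_m$. The search ends.
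For each $m$, its result agrees with $\eta$ on $E\cap Z_m$ once $n$ is large.

\begin{cor}
\label{cor:v}
There are computable chains of f.g.\ groups $E_s\geq Q$ and $E'_s\geq Q$, with unions $B$ and $B'$, and
computable sequences of admissible maps $v_s:E_s\to E'_s$ and $v'_s:E'_s\to E_{s+1}$, such that:
\begin{enumerate}
\item[(a)] for $x\in L$ and almost all $s$, we have $v_s(x)=\theta x$ and $v'_s(\theta x)=x$;
\item[(b)] for each $x\in B$ there is a computable function $\nu$ such that for all $s\geq\nu(n)$,
$$v_s(x)\equiv\theta x\pmod{p^nE'_s},\qquad v'_s(\theta x)\equiv x\pmod{p^nE_{s+1}}.$$
\end{enumerate}
\end{cor}
\begin{pf}
Applying the device alternately to $\theta$ and $\theta^{-1}$ gives (a). Since $B=L+I$, it
suffices to prove (b) for $x\in I$. Using $\theta x$ as a parameter, search for $b,b'$ and $q\in Q$ with
$x=p^nb+q$ and $\theta x=p^nb'+q$. Once $b\in E_s$ and $b'\in E'_s$, we have
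$v_s(x)-\theta x=p^n(v_sb-b')$ and $v'_s(\theta x)-x=p^n(v'_sb'-b)$.
\qed\end{pf}

\section{Groups of Finite Computable Dimension}
\label{sec:main}

\begin{thm}
\label{thm:main}
Every computable abelian group has computable dimension $1$ or $\omega$.
\end{thm}
\begin{pf}
Suppose the dimension is finite. By Theorem \ref{thm:infrank} the rank is finite. By
Proposition \ref{prop:reduce} it suffices to show that any two copies $B,B'$ which are
$p$-neighbors are computably isomorphic. If $T$ is not wide, this follows from
Proposition \ref{prop:easy} and Theorem \ref{thm:gon}. The same results apply if $T$ is wide and $G$ is
finite, by Lemma \ref{lemma:ce}. By Proposition \ref{prop:div}, the only case left is
the one treated in Proposition \ref{prop:last} below.
\qed\end{pf}

\begin{prop}
\label{prop:last}
Let $B$ have finite rank and finite computable dimension, with $G$ divisible of infinite
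rank. Then $B\cong_cB'$ for every $p$-neighbor $B'$ of $B$.
\end{prop}
\begin{pf}
We keep the notation of Lemma \ref{lemma:theta} and Corollary \ref{cor:v}. The plan is to build a
copy $C\cong_cB$ which follows $B'$ modulo higher and higher powers of $p$. We will then place
$C$ and $B'$ inside a single copy $X$, in such a way that Lemma \ref{lemma:split} applies to both.

\emph{The strategy.} We play on one board. We keep an index $s$ with $H\leq E_s$, and a list
$Y_0\leq\cdots\leq Y_d$ of subgroups of $C$. Here $Y_0=K$, and $Y_i$ is the part of $C$ built
by the end of our reply to the $i$-th signal. Let $p^{m_i}$ be the exponent of $(Y_i/Q)_p$.
In each round we compute the following data for $t=s,s+1,\ldots$ in turn.

Let $e$ be the restriction of $v'_tv_s$ to $H$. The \emph{level} is the largest $i\leq d$ such that
either $i=0$ or $e\equiv\id$ on $K$ modulo $p^{i+m_i}E_{t+1}$. Call $t$ \emph{quiet} if
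$e\equiv\id$ on $j(Y_i)$ modulo $p^iE_{t+1}$, and in that case let $e^*=\id$.
Otherwise, let $K^*=K+\{x\in H:e(x)=x\}$, and find an admissible embedding $e^*:H\to B$ which
fixes $K^*$ and is congruent to $e$ on $j(Y_i)$ modulo $p^iT$. Such a map exists. Indeed $e-\id$ maps
$K^*$ into $p^{i+m_i}T$, so Lemma \ref{lemma:extend}(b) applies to $e-\id$ and the natural map
$(j(Y_i)/Q)_p\to(H/K^*)_p$, and Lemma \ref{lemma:move}(a) restores injectivity.
Next choose $s^+>t$ so large that $E_{s^+}$ contains $e^*(H)$ and the proposed group, if there is one,
and that $e^*\equiv e$ on $j(Y_i)$ modulo $p^iE_{s^+}$.

We stop at the first $t$ for which $v_{s^+}e\equiv v_s$ on $j(Y_d)$ modulo $p^dE'_{s^+}$.
By Corollary \ref{cor:v}(b), every large $t$ has this property. If the round is a proposal and $t$ is quiet,
we accept. Otherwise we make the move $e^*:H\to E_{s^+}$. The new index is $s^+$.
Writing $j^+$ for the new identification, in either case we have on $Y_i$
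\begin{equation}
\label{eq:follow}
j^+\equiv ej\pmod{p^iE_{s^+}},\qquad v_{s^+}j^+\equiv v_sj\pmod{p^iE'_{s^+}}.
\end{equation}

In any play, apply Corollary \ref{cor:v}(b) to the generators of $K$. This gives a computable function
$\nu$ such that every round with $d\geq i$ and $s\geq\nu(i+m_i)$ has level at least $i$.

To see that the strategy is finitary, suppose that $d$ is eventually constant. From some round on
the level is $d$. Let $u$ be the restriction of $v_sj$ to $Y_d$ in such a round.
By (\ref{eq:follow}), $v_sj\equiv u$ modulo $p^dE'_s$ in all later rounds. So in all sufficiently
late rounds we have $ej\equiv v'_tu\equiv\theta^{-1}u$ on $Y_d$ modulo $p^dE_{t+1}$, and hence
$j^+\equiv\theta^{-1}u$ modulo $p^dE_{s^+}$. It follows that in the next round $ej\equiv j$.
Thus almost every round is quiet. Fix a complete computable play. Its limit $C$ satisfies
$C\cong_cB$.

\emph{A homomorphism $\rho:B'\to C$.} By (\ref{eq:follow}), for $c\in C$ the coset
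$v_sj(c)+p^nB'$ has an eventual value $\pi_n(c)$, and $\nu$ lets us compute it.
The kernel of the homomorphism $\pi_n$ is $p^nC$. For if $\pi_n(c)=0$, then (\ref{eq:follow}) gives
$v_sj(c)\in p^nE'_s$, and then $j^+(c)\in p^nE_{s^+}$, in all late rounds.
After a signal the current group is all of $E_{s^+}$, so $c\in p^nC$.

Each $x\in L$ belongs to the current group after every late signal, and by
Corollary \ref{cor:v}(a) it is fixed by all late moves. So it determines an element of $C$,
which we call $\rho(\theta x)$. This defines an admissible map $\rho$ on $\theta(L)$, computable from
$\jump$, with $\pi_n\rho(b)=b+p^nB'$.

We extend $\rho$ to $I'$. This is the one place where the condition $\gamma\in\Lambda$
is used. Let $\Z_p$ be the ring of $p$-adic integers, and put $M'=B'\otimes\Z_p$, $M=C\otimes\Z_p$, and
$\hat Q=Q\otimes\Z_p$. Write $\Div$ for the largest divisible submodule. The image of
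$\Div(B\otimes\Z_p)$ in $V\otimes\Q_p$ is a subspace invariant under automorphisms of $B$, and therefore under $\Lambda$.
Since $\psi$ induces an invertible element of $\Lambda$, the modules $\Div(M)$ and $\Div(M')$ both
have this subspace as their image.

So any $q\in\hat Q\cap\Div(M')$ can be written in $M$ as $x+y$, with $x\in\Div(M)$ and $y\in T(C)$.
The maps $\pi_n$ show that $Q\cap p^nB'\subseteq p^nC$, so $q$ has infinite height in $M$.
Hence $y$ lies in $G(C)$, which is divisible, and $q\in\Div(M)$. The inclusion of
$\hat Q\cap\Div(M')$ into $\Div(M)$ extends to $\Div(M')$. This gives a homomorphism
$$\mu:\hat Q+\Div(M')\to M$$
which is the identity on $\hat Q$.

The domain of $\mu$ contains $I'$. To see this, recall that f.g.\ $\Z_p$-modules are cotorsion, so the
quotient of a reduced module by a f.g.\ submodule is reduced. The quotient of
$I'\otimes\Z_p$ by $\hat Q+\Div(I'\otimes\Z_p)$ is therefore reduced. It is also an image of the divisible group
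$I'/Q$, so it is $0$. Next, the group $\{c\in C:\exists k\ p^kc\in Q\}$ embeds in $M$ with
cokernel free of $p$-torsion, because $\Z_p/\Z$ is uniquely $p$-divisible. So $\mu$ maps $I'$ into
that group. Since $B'=\theta(L)+I'$ and $\theta(L)\cap I'=Q$, we may define $\rho=\mu$ on $I'$.

The map $\rho:B'\to C$ is admissible. As $I'=Q+p^nI'$, the equation $\pi_n\rho(b)=b+p^nB'$ holds
for all $b\in B'$. Hence $\rho$ induces isomorphisms $B'/p^nB'\to C/p^nC$, and from $b$ and $n$ we can compute
$\rho(b)$ modulo $p^nC$.

\emph{The group $X$.} Embed $P'$ as a computable subgroup of a computable divisible $p$-group
$D$ of infinite rank. (Extend the embedding one step at a time, using the argument of
Lemma \ref{lemma:move}(a) to make the new elements avoid a growing finite set.) Take a computable chain
of finite groups $D_n\geq(E'_n/Q)_p$ with union $D$, and an increasing computable sequence $k_n$ with
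$p^{k_n}D_n=0$.

With $\jump$, extend the generators of $R'=\theta(R)$, together with a basis of a complement to
$P'[p]$ in $D[p]$, to copies of $\Z(p^\infty)$. Their sum $S$ satisfies $D=S\oplus I'/Q$ and
$S\cap P'=R'$. Write $S$ as the union of a $\jump$-computable chain of finite groups
$0=S_0\leq S_1\leq\cdots$.

The device preceding Corollary \ref{cor:v} gives a computable sequence of admissible maps $\rho_n:E'_n\to C$,
congruent to $\rho$ modulo $p^{k_n}C$, which agree with $\rho$ at each element of $\theta(L)$ for almost all $n$.
The difference $\rho_{n+1}-\rho_n$ maps $(E'_n/Q)_p$ into $p^{k_n}T(C)$. Take the largest $m\leq n$ such that
the stage-$n$ guesses at $S_0,\ldots,S_m$ form a chain in $D_n$ and this difference vanishes on the part of the
guessed $S_m$ where it is defined. By Lemma \ref{lemma:extend}(a), extend the difference to a map
$\chi_n:D_n\to T(C)$ which vanishes on the guessed $S_m$. Then each $x\in S$ has $\chi_n(x)=0$
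for almost all $n$.

Let $X$ be the direct limit of the groups $C\oplus D_n$ under the embeddings
$$(c,x)\mapsto(c+\chi_n(x),x).$$
It is a computable group, with $C$ as a computable subgroup and $X/C=D$. The formula
$\varepsilon(b)=(\rho_n(b),\bar b)$, for $b\in E'_n$, defines a computable homomorphism $\varepsilon:B'\to X$.
It is injective: if $\varepsilon(b)=0$, then $b\in T'$ and $\bar b=0$, so $b\in Q$ and $b=\rho_n(b)=0$.

The projection $X\to D$ has a section over $S$, which sends $x$ to $(0,x)\in C\oplus D_n$ for large $n$.
It also has a section over $I'/Q$, induced by $\varepsilon-\rho$. So $X\cong C\oplus D\cong B$,
and Lemma \ref{lemma:split}, applied in $X$, gives $C\cong_cX$.

It remains to check that the same lemma applies to $\varepsilon(B')$. For each $k$, the element
$\varepsilon(b)-\rho(b)=(\rho_n(b)-\rho(b),\bar b)$ lies in $p^kX$, as one sees by taking $n$ large.
So $\varepsilon$, like $\rho$, induces isomorphisms $B'/p^kB'\to X/p^kX$. By admissibility,
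$X=\varepsilon(B')+T(X)$, so the quotient is a $p$-group. Finally, $\varepsilon(B')$ is computable. Its image in $D$
is the computable group $P'$, and its intersection with $C$ is the computable group of elements whose order modulo $Q$
is prime to $p$. Therefore $B'\cong_cX\cong_cC\cong_cB$.
\qed\end{pf}

\section{Further Notes}
\label{sec:notes}

The argument allows $r=0$ and does not use the known results on $p$-groups or torsion groups.
So it includes a new proof of the dimension theorem of \cite{MN18}. It also places an algebraic
restriction on computably categorical groups. For $p$-groups this restriction is a consequence of the
classification in \cite{G80a,S81}.

\begin{cor}
In a computably categorical abelian group, for every prime $p$, the $p$-primary torsion
elements of infinite height form a group which is either finite or divisible.
\end{cor}
\begin{pf}
The rank is finite by Theorem \ref{thm:infrank}. If $T$ is not wide, then $G$ is divisible.
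Otherwise Proposition \ref{prop:div} applies.
\qed\end{pf}

We have not described which mixed groups of finite rank are computably categorical.
No simple description should be expected, since by \cite{MN18} computable categoricity
is already $\Pi^0_4$-complete for torsion groups. It would be interesting to know whether
it remains a $\Pi^0_4$ property on the class of all computable abelian groups.

\end{document}
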